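\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,geometry}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\D{\mathcal{D}^s}
\def\f{\varphi}
\def\eps{\varepsilon}
\def\Ds{(-\Delta)^{s}}
\def\sstar{{2^*_s}}
\def\proof{\noindent{\textbf{Proof. }}}
\def\QED{\hfill {$\square$}\goodbreak \medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title{Uniqueness and nondegeneracy for the\\ Hardy--Sobolev equation of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the positive finite energy solutions of the fractional Hardy--Sobolev equation for every order $0<s<n/2$, also in the presence of an attractive Hardy potential. They form a single orbit under dilations and are nondegenerate. For repulsive potentials we classify the radial solutions up to a sharp threshold when $s>1$, and we prove a symmetry conjecture of Musina and Nazarov when $s<1$.
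\end{abstract}

\noindent
{\small {\bf 2020 Mathematics Subject Classification:} 35R11; 35A02; 35B06; 45G10.}

\section{Introduction}
We study the problem
\begin{equation*}\tag{$\mathcal P_\lambda$}\label{eq:P}
\begin{cases}
\Ds u+\lambda|x|^{-2s}u=|x|^{-bq}u^{q-1}~,\quad u\in\D(\R^n)\\
u>0,
\end{cases}
\end{equation*}
where $n\ge1$, the order $s$ is any number in $(0,\frac n2)$, and
$$
q>2~,\qquad \frac nq-b=a:=\frac n2-s~,\qquad \lambda>-H_s .
$$
Here $H_s$ is the best constant in the Hardy inequality. For $q\le\sstar:=\frac{2n}{n-2s}$ and $\lambda=0$, this is the Euler--Lagrange equation of the Hardy--Sobolev inequality
\begin{equation}\label{eq:HS}
S_q\,\||x|^{-b}u\|_q^2\le\|(-\Delta)^{\frac s2}u\|_2^2~,\qquad u\in\D(\R^n).
\end{equation}
Problem (\ref{eq:P}) is invariant under the dilations $u_\delta(x)=\delta^{-a}u(x/\delta)$, $\delta>0$.

If $s=1$, or if $q=\sstar$ and $\lambda=0$, the extremals are explicit \cite{Li}. For $0<s<1$, $n\ge2$, $q<\sstar$ and $\lambda=0$, Musina and Nazarov \cite{MN} proved that the solution is unique up to dilations and nondegenerate; see also \cite{ABQ}. For $0<s<1$ and $\lambda<0$, uniqueness of minimizers is due to Ao, DelaTorre and Gonz\'alez \cite{ADG}, and nondegeneracy to De Nitti, Glaudo and K\"onig \cite{DGK}. Symmetry and asymptotics for $q=\sstar$ are in \cite{DMPS}. For $s=2$ the radial problem is a fourth order ODE, which was treated in \cite{BM,FK} by the method of \cite{AT}. For general $s>1$, minimizers in (\ref{eq:HS}) exist \cite{Yang} and are, up to sign, positive and radially decreasing \cite{MN2}. As pointed out in \cite{MN2}, their uniqueness and nondegeneracy had not been investigated for fractional $s>1$. The proofs in \cite{MN} use the Caffarelli--Silvestre extension and the monotonicity formula of \cite{FLS}, and are confined to $s<1$.

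Our first two theorems cover all orders. Their hypothesis is
\begin{equation}\label{eq:hyp}
-H_s<\lambda\le0,\quad\text{and}\quad
\begin{cases}\text{either}& 2<q<\sstar\\ \text{or}& q=\sstar,\ \lambda<0,\ n\ge2.\end{cases}
\end{equation}
To describe the solutions we need the function
$$
\Theta(z)=4^s\,\frac{\Gamma(s+\frac{a+z}2)\,\Gamma(s+\frac{a-z}2)}{\Gamma(\frac{a+z}2)\,\Gamma(\frac{a-z}2)}~,
$$
which decreases on $[0,a]$ from $\Theta(0)=H_s$ to $\Theta(a)=0$. We let $\sigma$ be the least positive zero of $\Theta+\lambda$, so that $\sigma=a$ for $\lambda=0$. A radial function $u$ is called {\em bell-shaped} if $t\mapsto e^{at}u(e^t)$ is even and nonincreasing on $(0,\infty)$.

\begin{Theorem}[Classification]\label{T:main}
Let $0<s<\frac n2$ and assume (\ref{eq:hyp}). Then (\ref{eq:P}) has a bell-shaped solution $U$, and
\begin{itemize}
\item[$i)$] $U$ is radially decreasing and smooth on $\R^n\setminus\{0\}$, and for some $C_1,C_2>0$
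$$
\frac{C_1|x|^{\sigma-a}}{1+|x|^{2\sigma}}\le U(x)\le\frac{C_2|x|^{\sigma-a}}{1+|x|^{2\sigma}}~;
$$
\item[$ii)$] the solutions of (\ref{eq:P}) are exactly the functions $U_\delta$, $\delta>0$;
\item[$iii)$] $\delta\mapsto U_\delta$ is a regular ${\cal C}^2$ curve in $\D(\R^n)$.
\end{itemize}
\end{Theorem}

Together with \cite{Yang,MN2}, this shows that for $q<\sstar$ equality holds in (\ref{eq:HS}) exactly for the multiples of the functions $U_\delta$ corresponding to $\lambda=0$.

The derivative $\dot U_\delta=\partial_\delta U_\delta$ solves the linearized problem
\begin{equation*}\tag{$\mathcal L_\delta$}\label{eq:lin}
\Ds\f+\lambda|x|^{-2s}\f=(q-1)|x|^{-bq}U_\delta^{q-2}\f~,\qquad\f\in\D(\R^n).
\end{equation*}

\begin{Theorem}[Nondegeneracy]\label{T:nondeg}
Let $0<s<\frac n2$ and assume (\ref{eq:hyp}). Then the solutions of (\ref{eq:lin}) are the multiples of $\dot U_\delta$.
\end{Theorem}

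For $\lambda>0$ symmetry may break \cite{ADG,MN}. When $s>1$ we can still classify the radial solutions, for as long as a bell-shaped one exists. Put
$$
\lambda^*=-\min_{a\le z\le a+2}\Theta(z)>0 .
$$
In the next statement $q>\sstar$ is allowed; the equations are then tested on radial functions only.

\begin{Theorem}[Radial solutions]\label{T:radial}
Let $1<s<\frac n2$ and $q>2$.
\begin{itemize}
\item[$i)$] If $-H_s<\lambda\le\lambda^*$, then (\ref{eq:P}) has a bell-shaped solution $U$, and every radial solution is a dilation of $U$. The radial solutions of (\ref{eq:lin}) are the multiples of $\dot U_\delta$.
\item[$ii)$] If $\lambda>\lambda^*$, then (\ref{eq:P}) has no bell-shaped solution. If in addition $s\le2$, it has no radial solution.
\end{itemize}
\end{Theorem}

For $s=2$ one finds $\lambda^*=(n-2)^2$, the value at which the characteristic roots of the ODE in \cite{BM} become complex.

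For $s<1$ and small $\lambda>0$, minimizers are radial by \cite[Theorem 1.3]{MN}. It is conjectured in \cite[Remark 5.1]{MN} that the same holds for all solutions. We prove this.

\begin{Theorem}[Symmetry of all solutions]\label{T:sym}
Let $n\ge2$, $0<s<1$ and $2<q<\sstar$. There is $\lambda_0>0$ such that for $-H_s<\lambda\le\lambda_0$ problem (\ref{eq:P}) has exactly one solution up to dilations, and this solution is radial.
\end{Theorem}

We do not settle the uniqueness of radial solutions for $s<1$ and large $\lambda$. As $\lambda\to\infty$ that problem formally rescales to the fractional Schr\"odinger equation on the line, for which uniqueness of all positive solutions is known only for part of the exponents \cite{JZZ}. The exact symmetry region for $\lambda>0$ also remains open.

Our proofs use a convolution equation on the line. In Section \ref{S:gap} we show that {\em every} bell-shaped solution is a nondegenerate local minimizer among even functions. For $s\ge1$ this comes from log-concavity of the kernel and the compound operator argument of total positivity theory \cite{Ka}. For $s<1$ the kernel is not log-concave, and we use a Markov operator that preserves monotone functions, in the sense of \cite{Da}. In Section \ref{S:main} we deduce uniqueness from the basins of attraction of the nonlinear power method \cite{Bo}. Log-concavity for $0<\lambda\le\lambda^*$ is proved in Section \ref{S:radial}.

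Some very recent papers use related ideas. Lu \cite{Lu} employs order two total positivity of the Riesz kernel in logarithmic variables (for $s\ge1$), and the Euler--Lagrange iteration, to study uniqueness of extremals in the unweighted Hardy--Littlewood--Sobolev inequality. A monotonicity preserving operator appears in \cite{XZZ} for the Choquard equation. Delaunay solutions of the critical equation of integer order are classified in \cite{Ko}.

{\small
\paragraph{Notation.} We write $\D=\D(\R^n)=\{u\in L^\sstar(\R^n)\,|\,(-\Delta)^{\frac s2}u\in L^2(\R^n)\}$, with norm $\|u\|=\|(-\Delta)^{\frac s2}u\|_2$. The inverse of $\Ds$ is the Riesz potential $If=C(n,s)|x|^{-2a}*f$. We put $p=q-1$, $q'=q/p$ and $\lambda^\pm=\max\{\pm\lambda,0\}$. For $f$ on $\R$, $\widetilde f(z)=\int_\R e^{zt}f(t)\,dt$ is the bilateral Laplace transform. A nonnegative function on $\R$ is {\em symmetric-decreasing} if it is even and nonincreasing on $(0,\infty)$. Convolution preserves this property, and it also preserves log-concavity \cite{Ka}.
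}

\section{Preliminaries on convolution equations}\label{S:prel}

We recall some classical facts, see \cite{He,Yaf}. The substitution $v(t)=e^{at}u(e^t)$ maps the radial functions in $\D$ isomorphically onto $H^s(\R)$, and turns dilations into translations. The operator $\Ds+\lambda|x|^{-2s}$ becomes the Fourier multiplier $L_\lambda$ with symbol $\Theta(i\xi)+\lambda$. One has $\Theta(i\xi)\ge H_s$, and $|\Theta(x+i\xi)|\asymp|\xi|^{2s}$ as $|\xi|\to\infty$, locally uniformly in $x$.

In all our theorems $\frac1q>\frac12-s$, so that $H^s(\R)\subset L^q(\R)$. Let $K_\lambda$ be the convolution kernel of $L_\lambda^{-1}$. Radial solutions of (\ref{eq:P}) then correspond to solutions of
\begin{equation}\label{eq:conv}
v=K_\lambda*v^p~,\qquad v\in H^s(\R)~,\quad v>0 .
\end{equation}
A symmetric-decreasing solution of (\ref{eq:conv}) will be called a {\em profile}.

For $\lambda=0$ we have $\widetilde K_0=1/\Theta$ in the strip $|{\rm Re}\,z|<a$, and
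\begin{equation}\label{eq:K0}
K_0(t)=c\int_{\S^{n-1}}(2\cosh t-2\omega_1)^{-a}\,d\omega=c'\int_\R k(t+y)k(y)\,dy~,
\end{equation}
where $c,c'>0$ and $k(t)=e^{-at}(1-e^{-2t})^{s-1}{\bf 1}_{t>0}$. The first expression is the Riesz kernel in polar coordinates. The second follows from $\widetilde k(z)=\frac12B(\frac{a-z}2,s)$.

We shall work under the following condition:
\begin{equation*}\tag{$\mathcal K$}\label{eq:K}
K_\lambda\in L^1\cap L^{q/2}\ \text{ is positive, even and strictly decreasing on }(0,\infty).
\end{equation*}

\begin{Lemma}\label{L:K}
Let $-H_s<\lambda\le0$. Then (\ref{eq:K}) holds, and $\widetilde K_\lambda(z)<\infty$ for $|z|<\sigma$. If $s\ge1$, then $K_0$ is log-concave.
\end{Lemma}

\proof
For $K_0$, positivity and monotonicity are clear from (\ref{eq:K0}). The function $k$ belongs to $L^r$ whenever $r(1-s)<1$. Young's inequality with $\frac1r=\frac12+\frac1q$ gives $K_0\in L^{q/2}$. If $s\ge1$, then $k$ is log-concave, and so is $K_0$. The claims for $\lambda<0$ follow from $K_\lambda=\sum_{j\ge0}|\lambda|^jK_0^{*(j+1)}$, since $|\lambda|\widetilde K_0(z)<1$ for $|z|<\sigma$.
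\QED

We need the Stieltjes representation theorem in the following form, see \cite[Chapter 7]{SSV}.

\begin{Proposition}\label{P:St}
Let $\Psi$ be meromorphic in $\mathbb C$ and real on $\R$, with ${\rm Im}\,\Psi<0$ in the upper half-plane. Assume that $0<\Psi<\infty$ on $(-\infty,0]$ and $\Psi(-\infty)=\infty$. Let $\sigma_j^2$, $\sigma_j>0$, be the zeros of $\Psi$. Then there are $c_j>0$ such that
$$
\frac1{\Psi(z^2)}=\sum_j\frac{2\sigma_jc_j}{\sigma_j^2-z^2}~.
$$
Near the imaginary axis, this is the Laplace transform of $\sum_jc_je^{-\sigma_j|t|}$.
\end{Proposition}

\begin{Lemma}\label{L:CM}
Let $0<s<1$ and $\tau=a+2s$. As a function of $\zeta=z^2$, $\Theta$ has negative imaginary part in the upper half-plane. For $\lambda>-H_s$ we have
\begin{equation}\label{eq:CM}
K_\lambda(t)=\sum_{j\ge0}c_je^{-\sigma_j|t|}~,\qquad\sum_{j\ge0}\frac{2\sigma_jc_j}{\sigma_j^2-\tau^2}=0~,
\end{equation}
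where $c_j>0$ and $\sigma=\sigma_0<\tau<\sigma_1<\sigma_2<\cdots$.
\end{Lemma}

\proof
The product formula for $\Gamma$ gives
$$
\Theta=H_s\prod_{j\ge0}\frac{1-\zeta/(a+2j)^2}{1-\zeta/(\tau+2j)^2}~.
$$
For ${\rm Im}\,\zeta>0$, the argument of the $j$-th factor is minus the angle under which the interval $[(a+2j)^2,(\tau+2j)^2]$ is seen from $\zeta$. These intervals are disjoint because $s<1$. Hence $-\pi<\arg\Theta<0$. In particular $\Theta+\lambda$ is decreasing on the real $\zeta$-axis away from its poles. It has one zero in $(0,\tau^2)$ and one between any two consecutive poles. Now apply Proposition \ref{P:St} to $\Theta+\lambda$. The second identity in (\ref{eq:CM}) says that $\tau$ is a pole of $\Theta$.
\QED

The next lemma is proved by moving planes in integral form, as in \cite{CLO}.

\begin{Lemma}\label{L:MP}
$a)$ Under (\ref{eq:hyp}), every solution of (\ref{eq:P}) is radial and nonincreasing in $|x|$.

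$b)$ Under (\ref{eq:K}), every solution of (\ref{eq:conv}) is a translate of a profile.
\end{Lemma}

\proof
$a)$ We have $u=I(F(\cdot,u))$, where $F(x,u)=\lambda^-|x|^{-2s}u+|x|^{-bq}u^p$ is strictly decreasing in $|x|$. For $\kappa\ge0$ let $\Sigma_\kappa=\{x_1>\kappa\}$, let $x^\kappa$ be the reflection of $x$ in $\partial\Sigma_\kappa$, and put $u^\kappa(x)=u(x^\kappa)$. Then
\begin{equation}\label{eq:refl}
u(x)-u^\kappa(x)=\int_{\Sigma_\kappa}I_\kappa(x,y)\big(F(y,u(y))-F(y^\kappa,u^\kappa(y))\big)\,dy~,\quad x\in\Sigma_\kappa,
\end{equation}
where $I_\kappa(x,y)=C(n,s)(|x-y|^{-2a}-|x^\kappa-y|^{-2a})>0$. Put
$$
A_\kappa=\Sigma_\kappa\cap\{u>u^\kappa\}~,\quad w=(u-u^\kappa){\bf 1}_{A_\kappa}~,\quad V=\partial_uF(\cdot,u){\bf 1}_{A_\kappa}~,
$$
and let $\mu$ be the finite measure $|x|^{-bq}u^q\,dx$. By (\ref{eq:refl}) and convexity, $0\le w\le I(Vw)$. Also $\int Vw^2<\infty$, because $w\le u$. By the Hardy and H\"older inequalities and (\ref{eq:HS}), the norm of $V^{1/2}IV^{1/2}$ in $L^2$ is
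$$
\sup_{\|\f\|=1}\int V\f^2\,dx\le\frac{\lambda^-}{H_s}+\frac p{S_q}\,\mu(A_\kappa)^{1-\frac2q}.
$$
If this norm is less than $1$, then $w=0$. So there is $\eps>0$, independent of $\kappa$, such that
\begin{equation}\label{eq:dich}
\mu(A_\kappa)=0\quad\text{or}\quad\mu(A_\kappa)\ge\eps .
\end{equation}

The first alternative holds for large $\kappa$. Let $\kappa_0\ge0$ be the least number such that it holds for all $\kappa>\kappa_0$. Since $u^\kappa$ is continuous in $\kappa$ for convergence in $\mu$-measure, $u\le u^{\kappa_0}$ a.e.\ in $\Sigma_{\kappa_0}$. If $\kappa_0>0$, this inequality is strict by (\ref{eq:refl}). Then $\mu(A_\kappa)\to0$ as $\kappa\to\kappa_0$, and (\ref{eq:dich}) contradicts the choice of $\kappa_0$. Thus $\kappa_0=0$. The direction $x_1$ was arbitrary, and $a)$ follows.

$b)$ We argue in the same way on $\R$, with $\kappa\in\R$, $d\mu=v^qdt$ and the kernel $K_\lambda$. Now (\ref{eq:dich}) follows from Young's inequality, which gives
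$$
\|w\|_q\le p\|K_\lambda\|_{q/2}\,\mu(A_\kappa)^{1-\frac2q}\|w\|_q .
$$
The number $\kappa_0$ is finite, since $v$ cannot be monotone on $\R$. If $v\not\equiv v^{\kappa_0}$, then $v<v^{\kappa_0}$ in $\Sigma_{\kappa_0}$, which is contradictory as before.
\QED

\section{The second even eigenvalue}\label{S:gap}

In this section we assume (\ref{eq:K}), write $K=K_\lambda$, and fix a profile $v$. We suppose that $s\ge1$ or that (\ref{eq:hyp}) holds.

Under (\ref{eq:hyp}), the function $e^{-at}v(t)$ is nonincreasing by Lemma \ref{L:MP}. As $v$ is even, $\log v$ is Lipschitz and
\begin{equation}\label{eq:a}
|v'|\le av .
\end{equation}
Hence $v\in H^1(\R)$ in both cases, and we can differentiate (\ref{eq:conv}):
\begin{equation}\label{eq:v'}
v'=p\,K*(v^{p-1}v').
\end{equation}
On the space $\mathcal H=L^2((0,\infty),v^qdt)$, with scalar product $\langle\cdot,\cdot\rangle$, we define
$$
T_\pm\chi(x)=\frac1{v(x)}\int_0^\infty\big(K(x-y)\pm K(x+y)\big)v^p(y)\chi(y)\,dy .
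$$
These operators are unitarily equivalent to the restrictions of $v^{\frac{p-1}2}L_\lambda^{-1}v^{\frac{p-1}2}$ to the even and to the odd functions in $L^2(\R)$. So they are compact, self-adjoint and positive definite. Their kernels are positive by (\ref{eq:K}). By (\ref{eq:conv}) and (\ref{eq:v'}),
$$
T_+1=1~,\qquad T_-\chi_0=\frac1p\,\chi_0~,\quad\text{where }\ \chi_0=-\frac{v'}v\ge0 .
$$
By the Perron--Frobenius theorem, $1$ and $\frac1p$ are the largest eigenvalues of $T_+$ and $T_-$, and both are simple. Let $\theta(v)$ be the second eigenvalue of $T_+$. Our aim is the inequality
\begin{equation}\label{eq:gap}
\theta(v)<\frac1p~.
\end{equation}

\begin{Lemma}\label{L:gap1}
Let $s\ge1$, and assume that $K_{\lambda^+}$ is log-concave. Then (\ref{eq:gap}) holds.
\end{Lemma}

\proof
Put $N=K_{\lambda^+}$ and $V=\lambda^-+pv^{p-1}$. Both are positive, even and continuous, and $N$ is strictly decreasing on $(0,\infty)$. Consider the operator
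$$
T=V^{\frac12}L_{\lambda^+}^{-1}V^{\frac12}\quad\text{on }L^2(\R).
$$
It is a compact perturbation of $\lambda^-L_{\lambda^+}^{-1}$, which has norm less than $1$. So its spectrum in $[1,\infty)$ is discrete. By the Perron--Frobenius theorem, the largest eigenvalue $\theta_1$ is simple, with an even eigenfunction $\psi_1>0$. On odd functions $T$ has a positive kernel on the half-line, and $V^{1/2}v'$ is an eigenfunction of constant sign there, with eigenvalue $1$. Hence $T\le1$ on odd functions.

Suppose that $\theta(v)\ge\frac1p$. The first two eigenfunctions of $T_+$, multiplied by $v$, span a two-dimensional space of even functions on which
$$
(L_\lambda\f,\f)\le p\int v^{p-1}\f^2\,dt~,\quad\text{that is,}\quad(L_{\lambda^+}\f,\f)\le\int V\f^2\,dt .
$$
By the min-max principle, $T$ has a second even eigenfunction $\psi_2\perp\psi_1$ with eigenvalue $\theta_2\ge1$. We take $\theta_2$ as large as possible. Then $0\le T\le\theta_2$ on $\psi_1^\perp$. So the norm of $T\otimes T$ on antisymmetric functions of two variables is $\theta_1\theta_2$, and it is attained at the continuous function
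$$
D(x,y)=\psi_1(x)\psi_2(y)-\psi_1(y)\psi_2(x).
$$

Identify antisymmetric functions with functions on $\{x<y\}$. Then $T\otimes T$ has the kernel
$$
\big(V(x)V(y)V(x')V(y')\big)^{\frac12}\,\big(N(x-x')N(y-y')-N(x-y')N(y-x')\big),
$$
which is continuous, and nonnegative because $N$ is log-concave. The quadratic form cannot be larger at $|D|$ than at $D$. Therefore this kernel vanishes whenever $D(x,y)D(x',y')<0$.

Since $\psi_2/\psi_1$ is even and nonconstant, there are $x<0<y$ with $D(x,y)\ne0$. For $(x',y')=(-y,-x)$ we have $D(x',y')=-D(x,y)$, and so
$$
N(x+y)^2=N(2x)N(2y).
$$
This forces the concave function $\log N$ to be affine on $[2x,2y]$, which is impossible because $N$ has a strict maximum at $0$.
\QED

\begin{Lemma}\label{L:gap2}
Let $0<s<1$ and assume (\ref{eq:hyp}). Then (\ref{eq:gap}) holds.
\end{Lemma}

\proof
We use the notation of Lemma \ref{L:CM} and proceed in three steps.

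\medskip\noindent
{\bf Step 1}: {\em $e^{\sigma t}v$ is nondecreasing.}
The inequality $q\le\sstar$ is equivalent to $pa\le\tau$. So $m:=(v^p)'+\tau v^p\ge0$ by (\ref{eq:a}). Put $e_\tau(t)=e^{-\tau t}{\bf 1}_{t>0}$. Then $v^p=e_\tau*m$, and $v=N*m$ with the continuous function $N=K*e_\tau$. We compute from (\ref{eq:CM}) that
$$
N(t)=\sum_j\frac{c_je^{\sigma_jt}}{\tau+\sigma_j}\quad(t<0)~,\qquad
N(t)=\sum_j\frac{c_je^{-\sigma_jt}}{\tau-\sigma_j}\quad(t>0).
$$
For $t>0$ the coefficient of $e^{-\tau t}$ has vanished, by the second identity in (\ref{eq:CM}). As $\sigma_0=\sigma$ and $\sigma_j>\tau$ for $j\ge1$, the function $e^{\sigma t}N$ is nondecreasing on $\R$. Hence so is $e^{\sigma t}v$.

It follows that on $(0,\infty)$
\begin{equation}\label{eq:mono}
\frac{\cosh\sigma_jx}{v(x)}\ \text{ is increasing,}\qquad\frac{e^{-\sigma_jx}}{v(x)}\ \text{ is nonincreasing,}
\end{equation}
and the latter function is strictly decreasing for $j\ge1$.

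\medskip\noindent
{\bf Step 2}: {\em $T_+$ preserves bounded nondecreasing functions.}
Since $T_+1=1$, it suffices to consider $\beta_\ell={\bf 1}_{(\ell,\infty)}$, $\ell>0$. The function $T_+\beta_\ell$ is continuous. By (\ref{eq:CM}), on $(0,\ell)$ it is a positive combination of the functions $\cosh(\sigma_jx)/v$. On $(\ell,\infty)$ the function $1-T_+\beta_\ell=T_+{\bf 1}_{(0,\ell)}$ is a positive combination of the functions $e^{-\sigma_jx}/v$. The claim follows from (\ref{eq:mono}).

\medskip\noindent
{\bf Step 3}: {\em conclusion.}
Put $S=T_+-T_-$. If $\chi\ge0$ is bounded and nontrivial, then
$$
S\chi(x)=2\sum_jc_j\,\frac{e^{-\sigma_jx}}{v(x)}\int_0^\infty e^{-\sigma_jy}v^p\chi\,dy
$$
is strictly decreasing. Thus $T_-=T_+-S$ preserves bounded, nonnegative, nondecreasing functions. The iterates $(pT_-)^k1$ converge in $\mathcal H$ to a positive multiple of $\chi_0$. Hence $\chi_0$ is nondecreasing.

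Write $\theta=\theta(v)$. The functions $\beta_\ell$ span a dense subspace of $\mathcal H$, so one of them has a nonzero projection $\chi$ on $\ker(T_+-\theta)$. If $\bar\beta_\ell$ is its mean value, then
$$
\chi=\lim_{k\to\infty}\theta^{-k}T_+^k(\beta_\ell-\bar\beta_\ell).
$$
By Step 2, $\chi$ is nondecreasing. It is also nonconstant, with $\langle\chi,1\rangle=0$. Chebyshev's inequality for monotone functions now gives $\langle\chi,\chi_0\rangle\ge0$ and $\langle\chi,S\chi_0\rangle<0$. Finally,
$$
\Big(\theta-\frac1p\Big)\langle\chi,\chi_0\rangle=\langle\chi,(T_+-T_-)\chi_0\rangle=\langle\chi,S\chi_0\rangle<0,
$$
so that $\theta<\frac1p$.
\QED

\section{Proof of Theorem \ref{T:main}}\label{S:main}

\begin{Lemma}\label{L:unique}
Assume (\ref{eq:K}), and suppose that every profile is in $H^1(\R)$ and satisfies (\ref{eq:gap}). Then there is exactly one profile.
\end{Lemma}

\proof
Write $K=K_\lambda$. Let $X$ be the set of symmetric-decreasing functions $w$ with $\|w\|_q=1$. It is closed in $L^q$. It is also connected, since normalized segments stay in $X$. Define
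$$
\Phi(w)=\frac{K*(|w|^{p-1}w)}{\|K*(|w|^{p-1}w)\|_q}~.
$$
This is a ${\cal C}^1$ map on the nonzero even functions of $L^q$, and $\Phi(X)\subset X$. Since $L^{q'}\subset H^{-s}$, its fixed points in $X$ are exactly the functions $v/\|v\|_q$, with $v$ a profile.

\medskip\noindent
{\bf Step 1}: {\em every fixed point $w=v/\|v\|_q$ attracts a neighbourhood.}
A direct computation gives $\Phi'(w)=p\,\Pi A$, where
$$
A\f=K*(v^{p-1}\f)~,\qquad\Pi\f=\f-w\int w^p\f\,dt .
$$
The operator $A$ is compact on $L^q$: approximate $K$ in $L^{q/2}$ and $v^{p-1}$ in $L^{q/(q-2)}$ by functions in ${\cal C}^\infty_0$. It commutes with the projection $\Pi$. Hence, if $\Pi A\f=\theta\f$ with $\theta\ne0$ and $\f\ne0$ even, then $\f/v\in\mathcal H$ is an eigenfunction of $T_+$ orthogonal to $1$. By (\ref{eq:gap}) the spectral radius of $\Phi'(w)$ is less than $1$, and the claim follows.

\medskip\noindent
{\bf Step 2}: {\em the set $\{K*w^p\,|\,w\in X\}$ is precompact in $L^q$.}
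By Young's inequality we may replace $K$ by a truncation $\min\{K,M\}$, with a uniformly small error. The functions in question are then symmetric-decreasing and bounded in $L^\infty\cap L^{q'}$. So they are dominated by $C\min\{1,|t|^{-1/q'}\}\in L^q$, and Helly's theorem applies.

\medskip\noindent
{\bf Step 3}: {\em every orbit in $X$ converges to a fixed point.}
The form $B(f,g)=\int f\,K*g$ is positive definite on $L^{q'}$. Put $E(w)=B(w^p,w^p)$. For $w\in X$, let $f=w^p$ and $g=\Phi(w)^p$. Then $B(g,f)=\|K*f\|_q\ge B(f,f)$ by H\"older's inequality. Therefore
$$
E(\Phi(w))-E(w)=2B(g-f,f)+B(g-f,g-f)\ge B(g-f,g-f).
$$
So $E$ strictly increases under $\Phi$, except at fixed points. Along an orbit $(w_k)$ we have $\|K*w_k^p\|_q\ge E(w_0)>0$, hence the orbit is precompact by Step 2. A limit point $w$ satisfies $E(\Phi(w))=E(w)$, so it is a fixed point. By Step 1 the whole orbit converges to it.

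\medskip
The basins of attraction of the fixed points are disjoint. They are open in $X$ by Step 1, and they cover $X$ by Step 3. As $X$ is connected and nonempty, there is exactly one of them.
\QED

\begin{Lemma}\label{L:decay}
Let $v\in H^1(\R)$ solve (\ref{eq:conv}). If $z>0$ and $e^{z|t|}K_\lambda\in L^1$, then $e^{z|t|}v$ is bounded.
\end{Lemma}

\proof
Put $\omega_R(t)=e^{z\min\{|t|,R\}}$. Since $\omega_R(t)\le e^{z|t-y|}\omega_R(y)$ and $v(\pm\infty)=0$, we get
$$
\sup\omega_Rv\le\|e^{z|t|}K_\lambda\|_1\,\sup\omega_Rv^p\le C+\tfrac12\sup\omega_Rv,
$$
with $C$ independent of $R$. Let $R\to\infty$.
\QED

\noindent
{\bf Proof of Theorem \ref{T:main}.}
By Lemmas \ref{L:K}, \ref{L:gap1}, \ref{L:gap2} and \ref{L:unique} there is exactly one profile $v$. Put $U(x)=|x|^{-a}v(\log|x|)$. Lemma \ref{L:MP} gives $ii)$ and the monotonicity of $U$.

Since $L_\lambda$ is an elliptic pseudodifferential operator and $v$ is positive and Lipschitz, the usual bootstrap shows that $v$ is smooth. By Lemmas \ref{L:K} and \ref{L:decay} and by (\ref{eq:a}), the function $f=v^p$ and its derivative are $O(e^{-(\sigma+2\eps)|t|})$ for some $\eps>0$.

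If $\eps$ is small, the only zero of $\Theta+\lambda$ in the strip $0\le{\rm Re}\,z\le\sigma+\eps$ is the simple zero $\sigma$. This is clear for $\lambda=0$. For $\lambda<0$ it follows from the growth of $\Theta$, from $\widetilde K_0'(\sigma)>0$, and from
$$
|\widetilde K_0(z)|<\widetilde K_0(\sigma)=|\lambda|^{-1}\qquad(0\le{\rm Re}\,z\le\sigma,\ z\ne\sigma).
$$
In this strip, $\widetilde v=\widetilde f/(\Theta+\lambda)$ is $O(|z|^{-1-2s})$ at infinity. Shifting the line of integration in the inversion formula, we obtain
$$
v(t)=\frac{\widetilde f(\sigma)}{|\Theta'(\sigma)|}\,e^{-\sigma t}+O(e^{-(\sigma+\eps)t})\qquad\text{as }t\to\infty .
$$
Thus $v\asymp e^{-\sigma|t|}$, which proves $i)$.

By (\ref{eq:a}), $v^{p-1}$ is bounded and Lipschitz, so it is a multiplier on $H^r(\R)$ for $0\le r\le1$. Iterating (\ref{eq:v'}) gives $v'\in H^{1+2s}(\R)$. Hence the translates of $v$ form a regular ${\cal C}^2$ curve in $H^s(\R)$, and $iii)$ follows.
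\QED

\section{The linearized problem and proof of Theorem \ref{T:nondeg}}\label{S:lin}

We may take $\delta=1$. Radial solutions of (\ref{eq:lin}) correspond to functions $\phi\in H^s(\R)$ with $\phi=p\,K_\lambda*(v^{p-1}\phi)$. The even and odd parts of $\phi$, divided by $v$, lie in the kernels of $T_+-\frac1p$ and $T_--\frac1p$. The first kernel is trivial by (\ref{eq:gap}), and the second is spanned by $\chi_0$. So $\phi$ is a multiple of $v'$, which corresponds to $-\dot U_1$.

To exclude nonradial solutions we use a derivative of $U$ as a strict supersolution, an idea from \cite{MN,DGK}. Let $\f$ be a nonradial solution. Reflections generate the orthogonal group, so $\f$ differs from one of its reflections. Taking the difference and rotating, we may assume that $\f\ne0$ is odd in $x_1$.

With the notation of Lemma \ref{L:MP}, put $V=\partial_uF(\cdot,U)$ and $\mathcal F=F(\cdot,U)$. We also denote by $I_0$ the integral operator on $\Sigma_0$ with kernel $I_0(x,y)$. Then $\f=I_0(V\f)$ on $\Sigma_0$. For $\eps>0$ and $x\in\Sigma_0$,
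$$
U(x-\eps e_1)-U(x+\eps e_1)=\int_{\Sigma_0}I_0(x,y)\big(\mathcal F(y-\eps e_1)-\mathcal F(y+\eps e_1)\big)\,dy .
$$
The integrand is nonnegative because $\mathcal F$ is radially decreasing. Divide by $2\eps$ and apply Fatou's lemma. For $w=-\partial_1U\ge0$ we obtain
$$
w\ge I_0(Vw+h)~,\qquad h=x_1\big(2s\lambda^-|x|^{-2s-2}U+bq|x|^{-bq-2}U^p\big).
$$
By (\ref{eq:hyp}), $h>0$ in $\Sigma_0$. Hence $w>I_0(Vw)\ge0$ there. Now we use
$$
2\f(x)\f(y)\le\f(x)^2\,\frac{w(y)}{w(x)}+\f(y)^2\,\frac{w(x)}{w(y)}
$$
and the symmetry of $I_0$ to get
$$
\int_{\Sigma_0}V\f^2\,dx=\int_{\Sigma_0}V\f\,I_0(V\f)\,dx\le\int_{\Sigma_0}V\f^2\,\frac{I_0(Vw)}w\,dx<\int_{\Sigma_0}V\f^2\,dx<\infty .
$$
This contradiction ends the proof.
\QED

\section{Log-concavity and proof of Theorem \ref{T:radial}}\label{S:radial}

Let $s>1$. Denote by $\Theta_1$ and $M$ the functions $\Theta$ and $K_0$ for the dimension $n+2$ and the order $s-1$. This change replaces $a$ by $a+2$, and
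$$
\Theta(z)=(a^2-z^2)\,\Theta_1(z)~,\qquad\widetilde M=1/\Theta_1\quad\text{for }|{\rm Re}\,z|<a+2 .
$$
In particular $\Theta<0$ on $(a,a+2)$ and $\Theta(a+2)=0$. For $0<\lambda\le\lambda^*$ we therefore have
\begin{equation}\label{eq:sigma}
a<\sigma<a+2~,\qquad a^2+\lambda\widetilde M(\sigma)=\sigma^2 .
\end{equation}

We start with a fact about ordinary differential equations.

\begin{Lemma}\label{L:ODE}
Let $W:(0,\infty)\to[a^2,\sigma^2]$ be nondecreasing. Let $g$ solve $g''=Wg$ on $(0,\infty)$, with $g(0)=1$ and $g(\infty)=0$, and extend it to an even function. Then $g$ is log-concave and $e^{-\sigma|t|}\le g\le e^{-a|t|}$. For every $y>0$, the function
$$
t\mapsto\frac{g(t+y)+g(t-y)}{g(t)}
$$
is nondecreasing on $(0,\infty)$ and does not exceed $2\cosh\sigma y$.
\end{Lemma}

\proof
Put $\rho=-g'/g$. Comparison with constant coefficients on $(t,\infty)$ gives $\sqrt{W(t)}\le\rho(t)\le\sigma$. So $\rho'=\rho^2-W\ge0$, and the first two claims follow. As $t\to\infty$ the quotient tends to $2\cosh(\rho(\infty)y)$. It remains to prove that it is nondecreasing.

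Fix $t>0$ with $t\ne y$, and rescale $g$ so that $g(t)=1$. Put
$$
\kappa=\sqrt{W(t)}~,\qquad r=\rho(t)\ge\kappa~,\qquad w=g'+rg .
$$
The derivative of the quotient at $t$ is $w(t+y)+w(t-y)$. We show that it is nonnegative.

If $y>t$, then the convexity of $g$ on $(0,\infty)$ gives
$$
w(t-y)\ge|g'(y-t)|\ge|g'(t+y)|\ge-w(t+y).
$$

Let $y<t$. Put $c(x)=\cosh\kappa x-\frac r\kappa\sinh\kappa x$, and let $y_0\in(0,\infty]$ be such that $\{c>0\}=(-\infty,y_0)$. Variation of constants for $g''-\kappa^2g=(W-\kappa^2)g$ yields, for $x>0$,
\begin{equation}\label{eq:vc}
w(x)=-\frac{r^2-\kappa^2}\kappa\sinh\kappa(x-t)+\int_t^xc(x'-x)\big(W(x')-\kappa^2\big)g(x')\,dx' .
\end{equation}
The integral is nonnegative for $x\ge t-y_0$, because $W$ is nondecreasing. This settles the case $y\le y_0$.

Finally, let $y_0<y<t$. The function $w=(r-\rho)g$ is nonincreasing on $(0,t)$. By (\ref{eq:vc}) and $\tanh\kappa y_0=\kappa/r$,
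$$
w(t-y)\ge w(t-y_0)\ge\frac{r^2-\kappa^2}\kappa\sinh\kappa y_0=\sqrt{r^2-\kappa^2}.
$$
On $(t,\infty)$ the function $g'^2-\kappa^2g^2$ is nonincreasing. So there $|g'|\le\sqrt{r^2-\kappa^2}+\kappa g$, and hence $-w(t+y)\le\sqrt{r^2-\kappa^2}$.
\QED

\begin{Lemma}\label{L:logc}
If $s>1$ and $0<\lambda\le\lambda^*$, then $K_\lambda$ is log-concave and satisfies (\ref{eq:K}).
\end{Lemma}

\proof
The Fourier transform of $K_\lambda$ is positive and integrable. So $K_\lambda$ is even and continuous, with a strict maximum at $0$. It is therefore enough to show that $K_\lambda$ is positive, integrable and log-concave.

\medskip\noindent
{\bf Case $s\ge2$.} Let $\mathcal W$ be the set of nondecreasing functions $W:(0,\infty)\to[a^2,\sigma^2]$. It is convex, and compact in $L^1(e^{-t}dt)$ by Helly's theorem. For $W\in\mathcal W$ take $g$ as in Lemma \ref{L:ODE} and define
$$
\widehat W(t)=a^2+\lambda\,\frac{M*g(t)}{g(t)}=a^2+\lambda\int_0^\infty M(y)\,\frac{g(t+y)+g(t-y)}{g(t)}\,dy .
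$$
By Lemma \ref{L:ODE} and (\ref{eq:sigma}), $\widehat W\in\mathcal W$. If $W_k\to W$, then $g_k\to g$ uniformly, by the bounds in Lemma \ref{L:ODE} and the uniqueness of $g$. So the map $W\mapsto\widehat W$ is continuous, and by Schauder's theorem it has a fixed point. The corresponding function $g$ satisfies
$$
-g''+a^2g+\lambda M*g=\gamma\,\delta_0\quad\text{on }\R~,\qquad\gamma=-2g'(0^+)>0,
$$
where $\delta_0$ is the Dirac mass. Taking Fourier transforms, we find $K_\lambda=\gamma^{-1}M*g$. Since $s-1\ge1$, $M$ is log-concave by Lemma \ref{L:K}. Hence $K_\lambda$ has the required properties.

\medskip\noindent
{\bf Case $1<s<2$.} We regard $\Theta$ and $\Theta_1$ as functions of $\zeta=z^2$. Since $\lambda=-\Theta(\sigma^2)$,
$$
\Psi(\zeta):=\frac{\Theta(\zeta)+\lambda}{\sigma^2-\zeta}=\Theta_1(\zeta)+(\sigma^2-a^2)\,\frac{\Theta_1(\zeta)-\Theta_1(\sigma^2)}{\zeta-\sigma^2}~.
$$
By Lemma \ref{L:CM}, $-\Theta_1$ maps the upper half-plane to itself, and its poles lie in $(\sigma^2,\infty)$. By the Nevanlinna representation \cite[Chapter 6]{SSV}, the last quotient equals
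$$
-\beta-\int\frac{d\nu(x)}{(x-\zeta)(x-\sigma^2)}~,
$$
where $\beta\ge0$ and $\nu$ is a positive measure carried by these poles. Thus ${\rm Im}\,\Psi<0$ in the upper half-plane. Moreover $\Psi>0$ on $(-\infty,\sigma^2)$ and $\Psi(-\infty)=\infty$. Proposition \ref{P:St} gives
$$
K_\lambda=\frac{e^{-\sigma|t|}}{2\sigma}*\sum_jc_je^{-\sigma_j|t|}~,\qquad c_j>0,\quad\sigma_j\ge\sigma .
$$
So $K_\lambda$ is positive, integrable and of class ${\cal C}^1$. For $t>0$,
$$
(e^{\sigma t}K_\lambda)'=\sum_j\frac{c_j}{\sigma+\sigma_j}\,e^{(\sigma-\sigma_j)t}
$$
is positive and nonincreasing. Hence $K_\lambda$ is log-concave on $(0,\infty)$. Being even and ${\cal C}^1$, it is log-concave on $\R$.
\QED

\noindent
{\bf Proof of Theorem \ref{T:radial}.}
$i)$ By Lemmas \ref{L:K} and \ref{L:logc}, condition (\ref{eq:K}) holds and $K_{\lambda^+}$ is log-concave. Existence and uniqueness follow from Lemmas \ref{L:MP}$\,b)$, \ref{L:gap1} and \ref{L:unique}. By (\ref{eq:v'}), $v'\in H^s(\R)$. The first paragraph of Section \ref{S:lin} gives the last assertion.

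$ii)$ Let $\lambda>\lambda^*$, let $v$ solve (\ref{eq:conv}), and put $f=v^p$. The function $1/(\Theta+\lambda)$ is analytic in a strip around the imaginary axis, where it is $O(|z|^{-2s})$. So $K_\lambda$ decays exponentially, and so does $v$ by Lemma \ref{L:decay}.

Let $z_*\in(0,\infty]$ be the supremum of the real $z$ with $\widetilde v(z)<\infty$. Since $f\le Ce^{-\eps|t|}v$, the function $\widetilde f$ is analytic for $0\le{\rm Re}\,z<z_*+\eps$. Also
$$
\widetilde f=(\Theta+\lambda)\,\widetilde v\qquad\text{for }0\le{\rm Re}\,z<z_* .
$$
If $z_*$ is finite, it is a singular point of $\widetilde v$, because $v>0$ \cite[Chapter II, \S5]{Wi}. Then $\Theta(z_*)+\lambda=0$. As $\Theta+\lambda>0$ on $[0,a+2]$, we conclude that $z_*>a+2$.

Suppose that $v$ is a profile, and put $h=v^p-\lambda v$. From $\Theta(a)=\Theta(a+2)=0$ we get
$$
\int_0^\infty h\cosh(at)\,dt=\int_0^\infty h\cosh((a+2)t)\,dt=0 .
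$$
But $h\not\equiv0$ changes sign at most once on $(0,\infty)$, and the quotient of the two hyperbolic cosines is strictly monotone. This is a contradiction.

Now let $s\le2$ and let $v$ be any solution. Put $z_1=a+2s$ if $s<2$, and $z_1=\infty$ if $s=2$. Then $\Theta>0$ on $(a+2,z_1)$, so $z_*\ge z_1$. Moreover $\Theta(z)\to\infty$ as $z\uparrow z_1$. This contradicts $\Theta+\lambda=\widetilde f/\widetilde v\le\|v\|_\infty^{p-1}$.
\QED

\section{Proof of Theorem \ref{T:sym}}\label{S:sym}

By Theorem \ref{T:main} we only need to consider small $\lambda>0$. We work on the cylinder $\mathcal C=\R\times\S^{n-1}$, with points $X=(t,\omega)$, $Y=(t',\omega')$, and put $v(X)=e^{at}u(e^t\omega)$. By the ground state representation \cite[Proposition 4.1]{FLSe},
$$
\|u\|^2=\mathcal Q(v,v):=H_s\int_{\mathcal C}v^2+\frac12\int_{\mathcal C}\int_{\mathcal C}\mathcal N(X,Y)\big(v(X)-v(Y)\big)^2 ,
$$
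where $\mathcal N=c\,(2\cosh(t-t')-2\omega\cdot\omega')^{-\frac{n+2s}2}$. Let $P$ be the operator of this form, whose domain is $H^s(\mathcal C)$. Its inverse $G$ has the kernel $C(n,s)(2\cosh(t-t')-2\omega\cdot\omega')^{-a}$, and $G1=1/H_s$. Problem (\ref{eq:P}) reads
$$
Pv+\lambda v=v^p~,\qquad\text{or}\qquad v=G(v^p-\lambda v).
$$
In particular $v\le Gv^p$. Since $q<\sstar$, the standard bootstrap shows that $v$ is smooth, that $v$ and $\nabla v$ are bounded, and that $v\to0$ as $|t|\to\infty$. Also $\max v\ge H_s^{1/(p-1)}$.

\medskip\noindent
{\bf Step 1}: {\em after a translation, $v$ is symmetric-decreasing in $t$.}
We repeat the proof of Lemma \ref{L:MP}$\,b)$ with $\Sigma_\kappa=\{t>\kappa\}$, $d\mu=v^qdX$, $h=v-v^\kappa$ and $w=h{\bf 1}_{A_\kappa}$. Since $\mathcal N$ is strictly decreasing in $|t-t'|$, we have $w\in H^s(\mathcal C)$ and $\mathcal Q(w,w)\le\mathcal Q(h,w)$, as in \cite{JW}. Hence
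$$
S_q\|w\|_q^2\le p\int v^{p-1}w^2\le p\,\mu(A_\kappa)^{1-\frac2q}\|w\|_q^2,
$$
which gives (\ref{eq:dich}). Suppose that $h\le0$ in $\Sigma_\kappa$ and $h\not\equiv0$. At a zero $X\in\Sigma_\kappa$ of $h$ we would have
$$
0=Ph(X)=-\int_{\Sigma_\kappa}\big(\mathcal N(X,Y)-\mathcal N(X,Y^\kappa)\big)h(Y)\,dY>0 .
$$
So $h<0$ in $\Sigma_\kappa$, and the argument ends as before.

Similarly, the odd solution $-\partial_tv$ of the linearized equation is positive in $\Sigma_0$. Test that equation in $\Sigma_0$ with $\f^2/(-\partial_tv)$, and use Picone's inequality for the positive kernel $\mathcal N(X,Y)-\mathcal N(X,Y^0)$. We obtain
\begin{equation}\label{eq:stab}
p\int_{\mathcal C}v^{p-1}\f^2\le\mathcal Q(\f,\f)+\lambda\int_{\mathcal C}\f^2
\end{equation}
for every $\f\in{\cal C}^\infty_0(\mathcal C\setminus\{t=0\})$ that is odd in $t$.

\medskip
Now let $\lambda_k\to0^+$, and let $v_k$ be corresponding solutions, symmetric-decreasing in $t$. We prove that $v_k$ converges in $H^s(\mathcal C)$ to the profile $v_0$ for $\lambda=0$. We pass to subsequences freely.

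\medskip\noindent
{\bf Step 2}: {\em $M_k=\max v_k$ is bounded.}
Suppose that $M_k\to\infty$. After a rotation, the corresponding functions $u_k$ on $\R^n$ satisfy $u_k(e_1)=M_k$ and $u_k\le M_k|x|^{-a}$. Put
$$
\eps_k=M_k^{-\frac{p-1}{2s}}~,\qquad w_k(y)=M_k^{-1}u_k(e_1+\eps_ky)\le|e_1+\eps_ky|^{-a}.
$$
Then $w_k(0)=1$, and $\Ds w_k=(1+o(1))w_k^p-o(1)w_k$ on compact sets. The upper bound shows that the functions $w_k(1+|y|)^{-n-2s}$ have uniformly small integrals outside large balls. By interior H\"older estimates, $w_k$ converges locally uniformly to a solution of $\Ds w=w^p$ in $\R^n$ with $0\le w\le1=w(0)$. As $1<p<\frac{n+2s}{n-2s}$, this contradicts the Liouville theorem of \cite{CLL}, by which every nonnegative classical solution vanishes.

\medskip\noindent
{\bf Step 3}: {\em convergence.}
By Step 2 and the integral equation, $(v_k)$ is equicontinuous. So it converges locally uniformly to a bounded solution $v\not\equiv0$ of $v=Gv^p$, which is symmetric-decreasing in $t$. The limit $v_\infty(\omega)=\lim_{t\to\infty}v(t,\omega)\le v$ solves the same equation.

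Take an odd function $\eta\in{\cal C}^\infty_0(\R\setminus\{0\})$, $\eta\not\equiv0$, and put $\eta_R(t)=\eta(t/R)$. Passing to the limit in (\ref{eq:stab}) with $\f=v_\infty\eta_R$ and using $Pv_\infty=v_\infty^p$, we get
$$
(p-1)\int_{\mathcal C}v_\infty^q\eta_R^2\le\frac12\int_{\mathcal C}\int_{\mathcal C}\mathcal N(X,Y)\,v_\infty(\omega)v_\infty(\omega')\big(\eta_R(t)-\eta_R(t')\big)^2\le\frac CR~.
$$
Letting $R\to\infty$ gives $v_\infty=0$. By monotonicity in $t$, it follows that $v_k\to0$ as $|t|\to\infty$, uniformly in $k$ and $\omega$. Therefore
$$
\|v_k\|_2\le H_s^{-1}\|v_k^p\|_2\le C+\tfrac12\|v_k\|_2 .
$$
So $(v_k)$ is bounded in $L^2$ and converges uniformly. Hence it converges in $L^q$, and by the equation in $H^s(\mathcal C)$. The limit is a positive solution for $\lambda=0$ and is even in $t$. By Theorem \ref{T:main} it equals $v_0$.

\medskip\noindent
{\bf Step 4}: {\em conclusion.}
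Consider the ${\cal C}^1$ map $(\lambda,v)\mapsto Pv+\lambda v-v_+^p$ on the functions in $H^s(\mathcal C)$ that are even in $t$. Its derivative in $v$ at $(0,v_0)$ is $P-pv_0^{p-1}$, a compact perturbation of an isomorphism. It is injective by Theorem \ref{T:nondeg}, because $v_0'$ is odd.

By the implicit function theorem, for small $\lambda$ the map has exactly one zero near $v_0$. This zero is positive by the maximum principle. It is independent of $\omega$, because rotations map it to zeros at the same distance from $v_0$. By Steps 1--3, for small $\lambda>0$ every solution of (\ref{eq:P}) coincides with it up to a dilation.
\QED

\end{document}
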